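\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Recurrence times and the finitary classification of Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We ask which features of the return times of a Markov chain survive every finitary recoding of the chain. If the return times have exponential tails, then by a theorem of Rudolph (1982) entropy is the only invariant of finitary isomorphism. We solve the classification problem for regular heavy tails, including power laws and stretched exponentials. Two such chains are finitarily isomorphic if and only if they have the same entropy and their stationary hitting probabilities agree up to a bounded shift of time. This happens exactly when each chain is a finitary factor of the other. It follows that no countable list of moments, or of other Borel numerical invariants, classifies Markov chains up to finitary isomorphism.
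\end{abstract}

\section{Introduction}

Let $T_{ii}$ be the return time of an irreducible, recurrent Markov chain to a state $i$. Chung \cite{Chung} showed that the finiteness of $\E T_{ii}^p$ does not depend on $i$, and he later asked what lies behind this fact. Aurzada, D\"oring, Ortgiese and Scheutzow \cite{ADOS} answered the question for generalized moments. For $f$ increasing to infinity, the finiteness of $\E f(T_{ii})$ is always independent of $i$ if and only if $f$ is submultiplicative up to a constant and grows subexponentially.

Changing the reference state is only one way of changing the description of a chain. One may also pass to words, or record whole excursions, or apply any other invertible code that reads a finite, random part of the path. This leads to the question of what exactly is intrinsic about a return time, that is, to the classification of chains up to such codes.

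Throughout, a \emph{chain} is a stationary, irreducible, aperiodic, positive recurrent Markov chain $X=(X_n)_{n\in\Z}$ on a countable state space. Its entropy is $h(X)\in[0,\infty]$. A process $Y$ is a \emph{finitary factor} of $X$ if it has the law of $\varphi(X)$, where $\varphi$ commutes with the shift and, for almost every $x$, there is an $r$ such that $\varphi(X)_0$ is almost surely constant on the event $\{X_n=x_n \text{ for } |n|\le r\}$. The processes are \emph{finitarily isomorphic} if $\varphi$ can be chosen invertible with a finitary inverse.

Keane and Smorodinsky \cite{KS1,KS2} proved that entropy classifies finite chains up to finitary isomorphism. Smorodinsky observed that this fails on countable state spaces, since a finitary factor of an i.i.d.\ sequence has exponential return times. Rudolph \cite{Rudolph} proved that entropy, if finite, does classify the chains with exponential return times. Spinka \cite{Spinka}, building on \cite{AS,MS}, recently gave a short proof that includes infinite entropy. It is also known that chains of equal entropy are finitarily isomorphic if two of their states have exactly the same return time distribution (see \cite[Section 2]{Spinka}). The general problem is recorded as unresolved in \cite[Section 3.3]{Serafin}, and we know of no earlier classification for heavy tails.

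To state our result, we call a positive sequence $(w_n)_{n\ge0}$ a \emph{weight} if
\begin{itemize}
\item[(W1)] $w_{n+1}/w_n\to1$;
\item[(W2)] $w_l\le C(k/l)^{3/2}w_k$ for some $C$ and all $1\le k\le l$;
\item[(W3)] $w_kw_l\le m_kw_{k+l}$ for all $1\le k\le l$, where $\sum_k km_k<\infty$.
\end{itemize}
Conditions (W1) and (W3) strengthen the two conditions of \cite{ADOS} for $f=1/w$. Every regularly varying sequence with $\sum nw_n<\infty$ is a weight: use Potter's bounds and $m_k=Cw_k$. So are $e^{-n^\beta}$ for $0<\beta<1$, $e^{-(\log n)^\gamma}$ for $\gamma>1$, and $e^{-n/\log n}$. These are eventually log-convex, and one can take $m_k=Cw_k^2/w_{2k}$. We say that the return time $T_{ii}$ is \emph{regular} if, for some weight $w$ and some $L\in\N$,
\[
\P(n<T_{ii}\le n+L)\asymp w_n\qquad\text{as } n\to\infty .
\]
Given chains $X$ and $Y$, fix any state $i$ of $X$ and any state $j$ of $Y$, and put
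\[
t_X(n):=\P(X_0=i)\,\P(T_{ii}>n),\qquad t_Y(n):=\P(Y_0=j)\,\P(T_{jj}>n).
\]
Thus $t_X(n)$ is the probability that the stationary chain, watched from time $0$, first visits $i$ at time $n$.

\begin{theorem}\label{thm:main}
Let $X$ be a chain for which $T_{ii}$ is regular, and let $Y$ be any chain. The following are equivalent:
\begin{itemize}
\item[(a)] $X$ and $Y$ are finitarily isomorphic;
\item[(b)] each of $X$ and $Y$ is a finitary factor of the other;
\item[(c)] both of the following hold:
\begin{itemize}
\item[(i)] $h(X)=h(Y)$,
\item[(ii)] there is an $s\in\N$ such that $t_X(n+s)\le t_Y(n)\le t_X(n-s)$ for all large $n$.
\end{itemize}
\end{itemize}
\end{theorem}

Condition (ii) says that very long excursions occur at the same rate in both chains, once their lengths are adjusted by a bounded amount. Everything else about the return time can be coded away. What remains is much more than the moments. For power laws, the constant in front of the tail is an invariant (Example~\ref{ex:power}), and even chains with asymptotically equal tails cannot be classified by countably many real parameters (Example~\ref{ex:borel}). We do not know a complete invariant for irregular return times, such as those supported on the squares.

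This paper has two further sections. Section~\ref{sec:ca} proves $(c)\Rightarrow(a)$. Section~\ref{sec:bc} proves $(b)\Rightarrow(c)$ and gives the examples. Since $(a)\Rightarrow(b)$ is trivial, the theorem follows.

\section{Proof of $(c)\Rightarrow(a)$}\label{sec:ca}

In this section we show that, under (c), both chains can be recoded so that they acquire the same return time distribution. The recodings act in a simple way on generating functions, and the right ones are found by taking a logarithm in a Banach algebra.

We fix the weight $w$ of $T_{ii}$ and write $C$ for constants that may change from line to line. Sequences are identified with their generating functions, and inequalities between them are meant coefficientwise. Let $\D$ be the closed unit disc. A \emph{law} is the generating function $F=\sum_{n\ge1}f_nz^n$ of an aperiodic distribution on $\N$ with finite mean. We set
\[
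\mu_F:=\frac1{F'(1)},\qquad U_F:=\frac1{1-F},\qquad K_F:=\mu_F\,\frac{1-F}{1-z}.
\]
Then $K_F(1)=1$, and $K_F$ has no zero in $\D$ by aperiodicity. If $F$ is the law of $T_{ii}$, then $K_F=\sum_n t_X(n)z^n$. We call $F$ regular if its distribution is regular with the weight $w$.

By (W1) there are $c,C>0$ such that, for every $k\in\N$ and all $n$ large enough in terms of $k$,
\[
ckw_n\le t_X(n)-t_X(n+kL)\le Ckw_n .
\]
Hence part (ii) of (c) is equivalent to
\begin{equation}\label{eq:Ow}
t_Y(n)-t_X(n)=O(w_n).
\end{equation}
The same bounds show that if $F$ is regular and $K_G-K_F$ has coefficients $O(w_n)$, then $G$ is regular, possibly with a larger $L$.

Define the following spaces of complex sequences:
\begin{gather*}
\cA:=\Big\{a:\ \|a\|:=\sup_n\frac{|a_n|}{w_n}<\infty\Big\},\qquad \cA_0:=\{a\in\cA: a(1)=0\},\\
\cB:=\Big\{\frac a{1-z}:a\in\cA_0\Big\},\qquad \|b\|_\cB:=\|(1-z)b\| .
\end{gather*}
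Note that $F\in\cA$ implies $K_F\in\cB$. The first two parts of our first lemma belong to the Banach algebra method in renewal theory, see \cite{CNW,Gruebel}.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item[(i)] Up to equivalent norms, $\cA$ and $\cB$ are Banach algebras. Moreover, $\cA\subset\cB$ and $\cA_0\cB\subset\cA_0$.
\item[(ii)] An element of $\cA$ or $\cB$ with no zero in $\D$ is invertible in that algebra.
\item[(iii)] If $R\in\cA$ has real coefficients, $R(0)>0$, and $R$ has no zero in $\D$, then $QR=P$ for some nonzero $P,Q\in\cA$ with $P,Q\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Letting $l\to\infty$ in (W3) gives $w_k\le m_k$, so $\sum kw_k<\infty$. Put $W(n):=\sum_{k>n}w_k$ and $M(x):=\sum_{k\ge x}km_k$. Then $W$ is summable, and $W(n)\le Cnw_n$ for $n\ge1$ by (W2).

For (i), take $a,a'\in\cA_0$ of norm at most $1$, and let $b=a/(1-z)$ and $b'=a'/(1-z)$. Then $b_n=-\sum_{k>n}a_k$, so $|b_n|\le W(n)$, and likewise for $b'$. Let $n\ge4$ and let $p\in[n/4,n/2]$ be an integer. The triangle $\{k+l\le n\}$ is covered by its parts $\{k\le p\}$ and $\{l\le n-p\}$, which meet in a rectangle. Therefore
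\begin{align*}
(ab')_n=\sum_{k+l\le n}a_ka'_l
={}&\sum_{k\le p}a_k(b'_{n-k}-b'_n)+\sum_{l\le n-p}a'_l(b_{n-l}-b_n)\\
&+b_pb'_n+b_nb'_{n-p}-b_pb'_{n-p}.
\end{align*}
The last three terms are each at most $W(p)W(n-p)\le Cp^2m_pw_n$ in modulus. Choosing $p$ to minimize $pm_p$, we get $p^2m_p\le CM(n/4)$. In the two sums, the term of index $0$ vanishes, and by (W2) the term of index $k$ is at most $Ckw_kw_{n-k}$. For $k\le 3n/4$ this is at most $Ck_*m_{k_*}w_n$, where $k_*=\min(k,n-k)$. Consequently, if $a_k=a'_k=0$ for $1\le k<N$, then
\begin{equation}\label{eq:key}
|(ab')_n|\le C\,M\big(\min(N,n/4)\big)\,w_n\qquad(n\ge4).
\end{equation}
With $N=1$ we obtain $\cA_0\cB\subset\cA_0$, together with the bound $\|ab'\|\le C\|a\|\|b'\|_\cB$ for all $a\in\cA_0$ and $b'\in\cB$. This makes $\cB$ a Banach algebra. By (W1), $\cA$ embeds continuously in $\cB$. Hence $\cA=\mathbb C\oplus\cA_0$ is a Banach algebra too.

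For (ii), let $\chi$ be a character of $\cB$ and let $\zeta=\chi(z)$. Since $\|z^k\|_\cB\le C/w_k$ grows subexponentially, $\zeta\in\D$. Given $b=a/(1-z)\in\cB$, put
\[
r:=\sum_{k\ge N}a_k(z^k-1)\in\cA_0 .
\]
As $N\to\infty$, the norm of $r$ stays bounded, and the polynomials $b-r/(1-z)$ converge to $b$ uniformly on $\D$. For $n<N$ the $n$th coefficient of $r^2/(1-z)$ is $r_0^2$, which tends to $0$. Together with \eqref{eq:key}, this gives
\[
\big\|(r/(1-z))^2\big\|_\cB=\big\|r^2/(1-z)\big\|\to0 .
\]
So $\chi(r/(1-z))\to0$, and $\chi(b)=b(\zeta)$. Gelfand's theorem now proves (ii) for $\cB$. If $a\in\cA$ has no zero in $\D$, then $1/a\in\cB$, and so
\[
\frac1a=\frac1{a(1)}-\frac{a-a(1)}{a(1)}\cdot\frac1a\in\cA .
\]

For (iii), choose a partial sum $R_0$ of $R$ with $|R-R_0|<|R_0|$ on $\D$. The coefficients of $1/R_0$ and $\log R_0$ are real and decay exponentially, so both series lie in $\cA$. By (ii), $S:=R/R_0-1$ has spectral radius less than $1$. Thus $\Lambda:=\log R_0+\log(1+S)$ is a real element of $\cA$ with $e^\Lambda=R$. Write $\Lambda=\Lambda_+-\Lambda_-$ by separating positive and negative coefficients. Then $\Lambda_\pm\in\cA$, and we may take $P=e^{\Lambda_+}$ and $Q=e^{\Lambda_-}$.
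\end{proof}

We next describe the recodings. Let $(\xi_k)_{k\in\Z}$ be i.i.d.\ \emph{letters} from a countable alphabet in which every letter has positive probability. Suppose that each letter has a length $\ell(\cdot)\in\N$, and that $\ell(\xi_0)$ has law $F$. The associated \emph{tower} is the stationary process obtained by laying intervals of lengths $\ell(\xi_k)$ end to end, and recording at each time the current letter and the position within its interval. By Abramov's formula \cite{Abramov}, its entropy is $\mu_FH(\xi_0)$, where $H$ denotes Shannon entropy.

A chain is finitarily isomorphic to the tower whose letters are its excursions from a fixed state. Likewise, suppose that we cut a tower, by a rule that inspects boundedly many letters, into i.i.d.\ \emph{pieces}. Then it is finitarily isomorphic to the tower whose letters are these pieces.

A \emph{marker} is a finite word of letters no two occurrences of which can overlap. Cutting at the end of each occurrence of a marker $v$ produces i.i.d.\ pieces. We denote the law of their length by $F^v$.

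\begin{lemma}\label{lem:marker}
Consider a tower with law $F$ and at least two letters.
\begin{enumerate}
\item[(i)] Every word is contained in markers $v$ for which $\mu_{F^v}$ is arbitrarily small.
\item[(ii)] For any marker $v$, we have $F\in\cA$ if and only if $F^v\in\cA$. In that case $K_{F^v}-K_F\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let a marker $v$ have probability $c$ and total length $d$. Given a cut at time $0$, there is a cut at time $n>0$ exactly when a letter starts at time $n-d\ge0$ and $v$ is spelled from there. So $U_{F^v}=1+cz^dU_F$. In particular $F^v$ is aperiodic. With $D:=1-F+cz^d$ we get
\[
F^v=\frac{cz^d}{D},\qquad \mu_{F^v}=c\mu_F,\qquad K_{F^v}=\frac cD\,K_F .
\]

For (i), let $u$ be a word, let $a\ne b$ be letters, and let $v=a^Nub^N$, where $N$ exceeds the number of letters of $u$. Suppose that $v$ overlaps its shift by $q$ letters. If $q\le N$, then $v$ is constant, which is false. If $q>N$, then the overlap has $e<2N$ letters. It begins with $\min(e,N)$ letters $a$ and ends with as many letters $b$, which is impossible. So $v$ is a marker, and $c\to0$ as $N\to\infty$.

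For (ii), both $D$ and $1/D=F^v/(cz^d)$ have summable coefficients, so neither vanishes in $\D$. By Lemma~\ref{lem:alg}(ii), $D\in\cA$ if and only if $1/D\in\cA$. By (W1), this is the stated equivalence. Finally $D(1)=c$, so $K_{F^v}-K_F=(c/D-1)K_F\in\cA_0\cB\subset\cA$.
\end{proof}

The following lemma is essentially known. It goes back to the marker and filler method of \cite{KS1,KS2}; for countable alphabets see \cite[Theorem 3.2]{MS} and \cite[Section 2]{Spinka}. We include a proof of the form that we need.

\begin{lemma}\label{lem:KS}
Two towers with the same non-degenerate law and the same entropy are finitarily isomorphic.
\end{lemma}

\begin{proof}
Let $\xi$ and $\eta$ be the two letter sequences. Lengths have finite mean and hence finite entropy, so
\[
H:=H(\xi_0\mid\ell(\xi_0))=H(\eta_0\mid\ell(\eta_0))\in[0,\infty].
\]
It suffices to find a stationary coupling in which $\ell(\xi_k)=\ell(\eta_k)=:\ell_k$ for all $k$ and each sequence is a finitary function of the other. Replacing each letter by its partner then gives the isomorphism of towers. If $H=0$, the letters are functions of their lengths and we are done. So let $H>0$. We work conditionally on $\ell=(\ell_k)$, and we fix a length $a$ of probability $f_a\in(0,1)$.

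\emph{Views and blocks.} Enumerate both alphabets. For $N\ge0$, the $N$th \emph{view} of $\xi$ is the following sequence. Its $k$th term is $\xi_k$ if $\xi_k$ is among the first $N$ letters and $\ell_{k+1},\dots,\ell_{k+N}$ are not all equal to $a$. Otherwise its $k$th term is $*$. Given $\ell$, the terms of a view are independent and take at most $N+1$ values, and they are determined by the corresponding terms of any later view. The $k$th term equals $\xi_k$ for all large $N$. The entropy per term, given $\ell$, is $1-f_a^N$ times the conditional entropy of a truncation of $\xi_0$ given $\ell_0$. It is therefore less than $H$ and tends to $H$. Views of $\eta$ are defined in the same way.

Cut $\Z$ before every $k$ with $\ell_{k-1}\ne a$ and $\ell_k=\dots=\ell_{k+M-1}=a$, and call the resulting intervals \emph{$M$-blocks}. They have more than $M$ elements and are unions of $M'$-blocks for $M'<M$. Let $I_M$ be the $M$-block containing $0$.

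Let $\alpha$ and $\beta$ be views of $\xi$ and $\eta$. A \emph{block coupling} of them is a coupling with the following two properties for some $M$. Given $\ell$, the restrictions $(\alpha_I,\beta_I)$ to different $M$-blocks $I$ are independent. The distribution on $I$ is a shift-invariant function of the terms of $\ell$ within a fixed distance of $I$.

For such a coupling, let $h(\alpha,\beta)$ be the expectation of $|I_M|^{-1}$ times the entropy of the distribution of $(\alpha_{I_M},\beta_{I_M})$ given $\ell$. Define $h(\alpha)$ and $h(\beta\mid\alpha)$ similarly. By stationarity these numbers do not change when $M$ is increased, and $h(\alpha)$ is the entropy per term. The process $(\ell,\alpha,\beta)$ is a factor of an i.i.d.\ sequence, and information is additive over blocks. So the ergodic theorem gives
\begin{equation}\label{eq:SMB}
-\frac1{|I_M|}\log\P(\beta_{I_M}\mid\alpha_{I_M},\ell)\to h(\beta\mid\alpha)\quad\text{almost surely as }M\to\infty .
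\end{equation}
The same holds with a later view of $\xi$ in place of $\beta$.

\emph{The refinement step.} Suppose that $h(\alpha,\beta)<H$. Choose a later view $\alpha'$ of $\xi$ with $h(\alpha,\beta)<h(\alpha')<H$. Then there are numbers $\gamma,\gamma'$ with
\[
h(\beta\mid\alpha)<\gamma<\gamma'<h(\alpha'\mid\alpha).
\]
Take $M$ large. For each $M$-block $I$ and each value of $\alpha_I$, partition $[0,1)$ into intervals in two ways. The lengths in the first partition are the conditional probabilities of the values of $\beta_I$, in decreasing order, with ties broken lexicographically. The lengths in the second are the conditional probabilities of the values of $\alpha'_I$, in lexicographic order. Use one uniform variable per block to select both $\beta_I$ and $\alpha'_I$. This gives a block coupling of $\alpha'$ and $\beta$ which induces the given coupling of $\alpha$ and $\beta$.

Call $I$ \emph{decided} if the interval of $\alpha'_I$ lies within a single interval of the first partition. In that case $\alpha'_I$ determines $\beta_I$. The intervals of the first partition with length at least $e^{-\gamma|I|}$ number at most $e^{\gamma|I|}$, and they fill an initial segment $[0,x)$. If $I$ is undecided, then the interval of $\alpha'_I$
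\begin{itemize}
\item is longer than $e^{-\gamma'|I|}$, or
\item is contained in $[x,1)$, or
\item has length at most $e^{-\gamma'|I|}$ and contains the right endpoint of one of these intervals.
\end{itemize}
For $I=I_M$, the probabilities of the first two events tend to $0$ by \eqref{eq:SMB}. That of the third is at most $e^{-(\gamma'-\gamma)M}$. So $\delta_M:=\P(I_M\text{ is undecided})\to0$. If $\beta$ is the $N$th view, then
\[
h(\alpha',\beta)\le h(\alpha')+\delta_M\log(N+1),
\]
which is less than $H$ for large $M$.

\emph{The limit.} Start from the zeroth views, whose joint entropy is $0$. Apply the refinement step alternately to $\xi$ and to $\eta$, with $\delta_M\le2^{-r}$ at step $r$. The resulting couplings are consistent, so they define a stationary coupling of $\xi$ and $\eta$. Almost surely there is a step refining the view of $\xi$ at which the block containing $0$ is decided and $\beta_0\ne*$. Both facts, and the value $\beta_0=\eta_0$, can be read from finitely many terms of $\xi$. Hence $\eta$ is a finitary function of $\xi$, and the converse holds by symmetry.
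\end{proof}

Now put $h:=h(X)$, which is positive because $T_{ii}$ is not constant. Call a law $F$ \emph{sparse} if $\mu=\mu_F$ satisfies $\mu\le1/2$ and
\[
-\mu\log\mu-(1-\mu)\log(1-\mu)+\mu\log2\le h .
\]
This holds for all small $\mu$ and is preserved when $\mu$ decreases. The geometric distribution maximizes entropy for a given mean, so a sparse law satisfies
\begin{equation}\label{eq:room}
\mu_F\big(H(F)+\log2\big)\le h .
\end{equation}
In particular, attaching independent labels to the lengths gives a tower with law $F$ and entropy $h$. By Lemma~\ref{lem:KS}, all such towers lie in one finitary isomorphism class, which we denote by $[F]$.

Part (i) of the next lemma is a thinning of a renewal process. Related operations appear in \cite{AS,Spinka}, in the study of loop shifts \cite{BBG}, and in the isomorphism theory of null recurrent chains \cite{AK,ALP}. Part (ii) shows that two thinnings can multiply $U_F$ by an essentially arbitrary positive element of $\cA$.

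\begin{lemma}\label{lem:move}
Let $F$ be sparse.
\begin{enumerate}
\item[(i)] If $0\le B\le F$ and $B\ne0$, then $1+BU_F=U_{F_1}$ for a sparse law $F_1$ with $[F_1]=[F]$.
\item[(ii)] Suppose also that $F$ is regular, and let $Q\in\cA$ be nonzero with $Q\ge0$. For all large $d$, and all $c>0$ small enough in terms of $d$, we have $1+cz^dQU_F=U_{F_2}$ for a sparse law $F_2$ with $[F_2]=[F]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let a letter be red and of length $n$ with probability $B_n$, and blue and of length $n$ with probability $f_n-B_n$. By \eqref{eq:room} we can add an independent label so that the tower has entropy exactly $h$. Now cut after every red letter. The pieces are i.i.d., and their length has generating function $F_1=B/(1-F+B)$. This gives $U_{F_1}=1+BU_F$, so $F_1$ is aperiodic, and $\mu_{F_1}=B(1)\mu_F\le\mu_F$. The tower lies in both $[F]$ and $[F_1]$.

For (ii), first apply (i) with $B=F/2$. Writing $V:=1/(1-F/2)$, we obtain
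\[
F_1=\tfrac12FV,\qquad VU_{F_1}=U_F .
\]
We have $V\in\cA$ by Lemma~\ref{lem:alg}(ii). By aperiodicity, all coefficients of $V$ from some index on are positive. Using $L$ consecutive ones and the regularity of $F$, we find $c_0>0$ and $d_0$ with $(F_1)_n\ge c_0w_n$ for all $n\ge d_0$.

For $d\ge d_0$, the series $z^dQV$ lies in $\cA$ and has no terms of degree less than $d_0$. So $B:=cz^dQV$ satisfies $0\le B\le F_1$ for small $c$. Applying (i) to $F_1$ and this $B$ gives
\[
U_{F_2}=1+cz^dQVU_{F_1}=1+cz^dQU_F .\qedhere
\]
\end{proof}

We can now assemble the first half of the theorem.

\begin{proof}[Proof of $(c)\Rightarrow(a)$ in Theorem~\ref{thm:main}]
By \eqref{eq:Ow}, the return times of both chains are regular. By Lemma~\ref{lem:marker}, $X$ and $Y$ are finitarily isomorphic to towers of entropy $h$ with sparse laws $F$ and $G$, where $K_F$ and $K_G$ differ from $t_X$ and $t_Y$ by elements of $\cA$. So $F$ and $G$ are regular, and $K_G-K_F\in\cA_0$. Since $1/K_F\in\cB$ and $\cA_0\cB\subset\cA$,
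\[
R:=\frac{U_F}{U_G}=\frac{\mu_F}{\mu_G}\,\frac{K_G}{K_F}=\frac{\mu_F}{\mu_G}\Big(1+\frac{K_G-K_F}{K_F}\Big)\in\cA .
\]
Also $R(0)=1$, and $R$ has no zero in $\D$. Lemma~\ref{lem:alg}(iii) provides nonzero $P,Q\ge0$ in $\cA$ with
\[
QU_F=PU_G .
\]
Apply Lemma~\ref{lem:move}(ii) to $(F,Q)$ and to $(G,P)$, with the same $d$ and $c$. As $1+cz^dQU_F=1+cz^dPU_G$, both applications produce the same law $F_2$. Therefore $[F]=[F_2]=[G]$.
\end{proof}

\section{Proof of $(b)\Rightarrow(c)$}\label{sec:bc}

In this section we show that finitary factor maps in both directions force \eqref{eq:Ow}, however large their coding windows are. We use them only to place a set of renewal times of $Y$ between two sets of renewal times distributed like those of $X$. Lemma~\ref{lem:nest} turns such inclusions into linear inequalities between the tails, and Lemma~\ref{lem:sieve} inverts these inequalities.

For a stationary, ergodic, nonempty random set $A\subset\Z$, a \emph{gap} is the interval between two consecutive points. Let
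\[
t_A(n):=\P(0\in A,\ A\cap[1,n]=\emptyset)
\]
be the frequency of gaps longer than $n$. If $A$ is the set of cuts of a tower with law $F$, then $t_A$ is the coefficient sequence of $K_F$.

\begin{lemma}\label{lem:nest}
If $A\supset A'$ are two such sets on the same probability space, then for every $n\ge1$,
\[
\sum_{k\ge1}t_A(kn-1)\le\sum_{k\ge1}t_{A'}(kn-1)\le1 .
\]
\end{lemma}

\begin{proof}
Fix $x\in A'$ and let $y\to\infty$ through $A'$. Sum $\lfloor g/n\rfloor$ over the lengths $g$ of the gaps of $A$ in $[x,y]$, and divide by $y-x$. The result is at most $1$, and by the ergodic theorem it converges to $\sum_kt_A(kn-1)$. The same holds for $A'$. Every gap of $A'$ is a union of gaps of $A$, and $g\mapsto\lfloor g/n\rfloor$ is superadditive. This gives the inequality.
\end{proof}

\begin{lemma}\label{lem:sieve}
Let $(\Delta(n))_{n\ge1}$ be absolutely summable, and put $e(n):=\sum_{k\ge1}\Delta(kn)$. If $e(n)=O(w_n)$, then $\Delta(n)=O(w_n)$.
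\end{lemma}

\begin{proof}
Let $\Pi$ be the product of the first $r$ primes, and let $\omega(q)$ be the number of prime factors of $q$. By inclusion and exclusion,
\[
\sum_{k:\ \gcd(k,\Pi)=1}\Delta(kn)=\sum_{q\mid\Pi}(-1)^{\omega(q)}e(qn).
\]
As $r\to\infty$, the left-hand side tends to $\Delta(n)$. Hence, by (W2),
\[
|\Delta(n)|\le\sum_{q\ge1}|e(qn)|\le Cw_n\sum_{q\ge1}q^{-3/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of $(b)\Rightarrow(c)$ in Theorem~\ref{thm:main}]
Factor maps do not increase entropy, so $h(Y)=h(X)>0$. In particular, both excursion towers have at least two letters. Realize $Y=\varphi(X)$ and $X'=\psi(Y)$, where $\varphi$ and $\psi$ are finitary and $X'$ has the law of $X$. Let $A_1:=\{n:X'_n=i\}$, so that $t_{A_1}=t_X$.

Since $\psi$ is finitary, some finite pattern in $Y$ of positive probability forces $0\in A_1$. Extend this pattern to a word of excursions from $j$, and then, by Lemma~\ref{lem:marker}(i), to a marker $v$. A fixed translate $A_2$ of the set of ends of occurrences of $v$ is then almost surely contained in $A_1$.

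The event $\{0\in A_2\}$ depends on finitely many coordinates of $Y$, so it is forced by a finite pattern in $X$. In the same way we obtain a marker for the excursions of $X$ from $i$, and a translate $A_3$ of its set of ends, with
\[
A_1\supset A_2\supset A_3 .
\]
Lemma~\ref{lem:marker}(ii), applied to $X$, gives $t_{A_3}(n)-t_X(n)=O(w_n)$.

Put $\Delta(n):=t_{A_2}(n-1)-t_X(n-1)$. Applying Lemma~\ref{lem:nest} to both inclusions, and then (W1) and (W2), we get
\[
0\le\sum_{k\ge1}\Delta(kn)\le\sum_{k\ge1}\big(t_{A_3}(kn-1)-t_X(kn-1)\big)\le C\sum_{k\ge1}w_{kn}\le Cw_n .
\]
By Lemma~\ref{lem:sieve}, $t_{A_2}(n)-t_X(n)=O(w_n)$.

Let $G$ be the law of $T_{jj}$, so that $t_{A_2}$ is the coefficient sequence of $K_{G^v}$. Since $T_{ii}$ is regular, the last estimate shows that $G^v$ is regular, and so $G^v\in\cA$. Now Lemma~\ref{lem:marker}(ii), applied to $Y$, gives $t_Y(n)-t_{A_2}(n)=O(w_n)$. This proves \eqref{eq:Ow}.
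\end{proof}

For exact power laws, the invariant reduces to two numbers besides the entropy.

\begin{example}\label{ex:power}
Consider the chains that have a state $i$ with
\[
\P(X_0=i)\,\P(T_{ii}=n)=\alpha c\,n^{-\alpha-1}\big(1+O(1/n)\big)
\]
for some $\alpha>1$ and $c>0$. Then $t_X(n)=cn^{-\alpha}+O(n^{-\alpha-1})$. By Theorem~\ref{thm:main} and \eqref{eq:Ow}, the triple $(h(X),\alpha,c)$ is a complete invariant of finitary isomorphism within this family. The finiteness of generalized moments detects $\alpha$, but not $c$.
\end{example}

Without control of the error term, no such list of parameters exists.

\begin{example}\label{ex:borel}
For $x\in\prod_{k\ge0}\{0,\dots,k\}$, let $s_x$ be the piecewise linear function on $[1,\infty)$ with nodes $s_x(4^k)=x_k$. Its slope is at most $1/3$ in modulus and tends to $0$. Put
\[
t_x(n):=\tfrac14\big(n+s_x(n)\big)^{-2}\quad(n\ge1),\qquad t_x(0):=1-\sum_{n\ge1}t_x(n).
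\]
This sequence is strictly decreasing, and $t_x(n)-t_x(n+1)\sim\frac12n^{-3}$.

Consider the chain on $\{0,1,\dots\}$ that moves from $n$ to $n+1$ with probability $t_x(n+1)/t_x(n)$, and to $0$ otherwise. Its stationary distribution is $t_x$, and its entropy is at most $\log2$. Split the state $1$ into copies, chosen independently at each visit according to a geometric distribution, so that the entropy becomes $1$. The resulting chain $X^x$ depends on $x$ in a Borel way. Its return time to $0$ is regular with $w_n\asymp n^{-3}$, and $t_{X^x}=t_x$.

All these chains have the same entropy, asymptotically equal tails $t_x$, and the same finite moments $\E f(T_{00})$, $f\ge0$. However, $t_x(n)-t_y(n)=O(n^{-3})$ holds exactly when $s_x-s_y$ is bounded. By Theorem~\ref{thm:main},
\[
X^x\text{ and }X^y\text{ are finitarily isomorphic}\iff\sup_k|x_k-y_k|<\infty .
\]
Rosendal \cite{Rosendal} proved that every $\sigma$-compact equivalence relation on a Polish space is Borel reducible to the relation on the right. This includes the relation $E_1$ of eventual equality of sequences in $[0,1]$. By Kechris and Louveau \cite{KL}, $E_1$ is not Borel reducible to the orbit relation of any Borel action of a Polish group. Hence no Borel assignment of countably many real numbers, or of a countable structure up to isomorphism, is a complete invariant for finitary isomorphism of Markov chains.
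\end{example}

\begin{thebibliography}{ADOS11}

\bibitem[AK94]{AK} J.~Aaronson and M.~Keane. Isomorphism of random walks. \emph{Israel J. Math.} 87 (1994), 37--63.

\bibitem[ALP94]{ALP} J.~Aaronson, T.~Liggett and P.~Picco. Equivalence of renewal sequences and isomorphism of random walks. \emph{Israel J. Math.} 87 (1994), 65--76.

\bibitem[Abr59]{Abramov} L.~M. Abramov. The entropy of a derived automorphism. \emph{Dokl. Akad. Nauk SSSR} 128 (1959), 647--650.

\bibitem[AS21]{AS} O.~Angel and Y.~Spinka. Markov chains with exponential return times are finitary. \emph{Ergodic Theory Dynam. Systems} 41 (2021), 2918--2926.

\bibitem[ADOS11]{ADOS} F.~Aurzada, H.~D\"oring, M.~Ortgiese and M.~Scheutzow. Moments of recurrence times for Markov chains. \emph{Electron. Commun. Probab.} 16 (2011), 296--303.

\bibitem[BBG06]{BBG} M.~Boyle, J.~Buzzi and R.~G\'omez. Almost isomorphism for countable state Markov shifts. \emph{J. Reine Angew. Math.} 592 (2006), 23--47.

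\bibitem[CNW73]{CNW} J.~Chover, P.~Ney and S.~Wainger. Functions of probability measures. \emph{J. Analyse Math.} 26 (1973), 255--302.

\bibitem[Chu54]{Chung} K.~L. Chung. Contributions to the theory of Markov chains II. \emph{Trans. Amer. Math. Soc.} 76 (1954), 397--419.

\bibitem[Gr\"u83]{Gruebel} R.~Gr\"ubel. Functions of discrete probability measures: rates of convergence in the renewal theorem. \emph{Z. Wahrsch. Verw. Gebiete} 64 (1983), 341--357.

\bibitem[KS79a]{KS1} M.~Keane and M.~Smorodinsky. Bernoulli schemes of the same entropy are finitarily isomorphic. \emph{Ann. of Math.} 109 (1979), 397--406.

\bibitem[KS79b]{KS2} M.~Keane and M.~Smorodinsky. Finitary isomorphisms of irreducible Markov shifts. \emph{Israel J. Math.} 34 (1979), 281--286.

\bibitem[KL97]{KL} A.~S. Kechris and A.~Louveau. The classification of hypersmooth Borel equivalence relations. \emph{J. Amer. Math. Soc.} 10 (1997), 215--242.

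\bibitem[MS24]{MS} T.~Meyerovitch and Y.~Spinka. Entropy-efficient finitary codings. \emph{J. Mod. Dyn.} 20 (2024), 1--49.

\bibitem[Ros05]{Rosendal} C.~Rosendal. Cofinal families of Borel equivalence relations and quasiorders. \emph{J. Symbolic Logic} 70 (2005), 1325--1340.

\bibitem[Rud82]{Rudolph} D.~J. Rudolph. A mixing Markov chain with exponentially decaying return times is finitarily Bernoulli. \emph{Ergodic Theory Dynam. Systems} 2 (1982), 85--97.

\bibitem[Ser06]{Serafin} J.~Serafin. Finitary codes, a short survey. arXiv:math/0608252, 2006.

\bibitem[Spi25]{Spinka} Y.~Spinka. A new proof of finitary isomorphism for Markov chains. arXiv:2506.04069, 2025.

\end{thebibliography}

\end{document}
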